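\documentclass[11pt,oneside,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Sch}{\mathfrak{S}}
\renewcommand{\phi}{\varphi}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{theorem}[Thm]{Theorem}
\newtheorem{lemma}[Thm]{Lemma}

\begin{document}
\sloppy
\title[Trace class perturbations of normal operators]
{Invariant subspaces of trace class perturbations of normal and subnormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that every trace class perturbation of a subnormal operator has a nontrivial invariant subspace, and that every nonscalar trace class perturbation of a normal operator has a nontrivial hyperinvariant subspace. This solves Pearcy's problem on rank one perturbations of diagonal operators. The proof rests on a localization of the spectrum, for which the trace class condition is sharp.
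\end{abstract}

\maketitle

\section{Introduction and main results}

Let $H$ be a separable infinite-dimensional complex Hilbert space, and let $T$ be a bounded operator on $H$. A closed subspace of $H$ is nontrivial if it differs from $\{0\}$ and $H$, and is hyperinvariant for $T$ if it is invariant under all operators commuting with $T$. An operator is subnormal if it is the restriction of a normal operator to an invariant subspace.

Given a closed set $F\subset\CC$, denote by $\XX_T(F)$ the set of all $x\in H$ for which there is an analytic function $x(\cdot):\CC\setminus F\to H$ with
$$
(T-\zeta)x(\zeta)=x,\qquad \zeta\in\CC\setminus F.
$$
This is a linear manifold, and its closure is hyperinvariant for $T$. For a normal operator it is the range of the spectral projection of $F$.

If the spectrum of a normal operator lies on a smooth curve, then its Schatten class perturbations have invariant subspaces. This goes back to Macaev, see \cite[Chapter~6]{RR}. For planar spectra the first case is already difficult. A problem of Pearcy from the 1970s, see \cite{FJKP,GG2,Io}, asks whether
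\begin{equation}
\label{e0}
T=N+\langle\,\cdot\,,v\rangle u,\qquad Ne_n=\lambda_ne_n,
\end{equation}
always has a nontrivial invariant subspace. Here $\{e_n\}$ is an orthonormal basis, $\{\lambda_n\}$ is bounded, and $u=\sum u_ne_n$, $v=\sum v_ne_n$ belong to $H$.

Foias, Jung, Ko, and Pearcy \cite{FJKP} found hyperinvariant subspaces for nonscalar operators \eqref{e0} with $\{u_n\},\{v_n\}\in\ell^{2/3}$. Fang and Xia \cite{FX} replaced $\ell^{2/3}$ by $\ell^1$ and allowed any finite rank. The strongest results known to us are due to Gallardo-Guti\'errez and Gonz\'alez-Do\~na: it suffices that one of the two sequences be summable \cite{GG1}, or that \cite{GG2}
$$
\sum_n\Bigl(|u_n|^2\log\frac1{|u_n|}+|v_n|^2\log\frac1{|v_n|}\Bigr)<\infty .
$$
Some nondiagonal normal operators were treated, under additional hypotheses, by Klaja \cite{Kl} and by Putinar and Yakubovich \cite{PY}.

Our aim is to remove all such hypotheses. We allow any normal, or even subnormal, operator and any perturbation of trace class.

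\begin{theorem}\label{t1} Let $S$ be subnormal, let $K$ be of trace class, and let $T=S^*+K$. Then $\XX_T(\Delta)\ne\{0\}$ for every closed disc $\Delta$ of positive radius centered at a point of $\sigma(T)$.
\end{theorem}

In the language of \cite{EP}, the whole spectrum of $T$ is localizable. This leads to our main result.

\begin{theorem}\label{t2} Let $K$ be of trace class.
\begin{itemize}
\item[(a)] If $N$ is normal and $N+K$ is not a multiple of the identity, then $N+K$ has a nontrivial hyperinvariant subspace.
\item[(b)] If $S$ is subnormal, then $S+K$ has a nontrivial invariant subspace.
\end{itemize}
\end{theorem}

Part (a) answers Pearcy's question. For $K=0$, part (b) is the theorem of S.~Brown \cite{B1}.

The trace class is the exact limit for Theorem~\ref{t1}. We write $s_j(K)$ for the singular values of $K$ and $\DD$ for the open unit disc.

\begin{theorem}\label{t3} Let $N$ be a diagonal operator whose eigenvalues form a dense subset of $\DD$. Given any positive numbers $\omega_n\to\infty$, there is a compact operator $K$ with
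$$
s_1(K)+\dots+s_n(K)\le\omega_n,\qquad n\ge1,
$$
such that $T=N+K$ has spectrum $\overline\DD$ and $\XX_T(F)=\XX_{T^*}(F)=\{0\}$ for every closed set $F$ which does not contain $\overline\DD$.
\end{theorem}

For $\omega_n=\log(n+1)$, this $K$ belongs to all Schatten classes $\Sch_p$, $p>1$. We do not know whether every $\Sch_p$ perturbation of a normal operator has an invariant subspace of some other kind.

\subsection{}\label{ss11} Our approach has some features in common with the work of Baranov, Belov, and Borichev \cite{BBB} on Riesz bases in Fock type spaces. They treat the discrete Hilbert transform $\{a_\lambda\}\mapsto\sum a_\lambda/(z-\lambda)$ as an operator into a space defined by an area integral, with a weight built from the generating function. Point values are recovered from the parts of the plane where the weight is under control. They also show that such an area norm need not be equivalent to a norm on the real line.

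The same Cauchy sums model the operators \eqref{e0}, see \cite{Ba}, and we use area integrals in place of the contour integrals by which the spectrum is usually cut. The sum $\|(N-z)^{-1}u\|^2=\sum|u_n|^2/|z-\lambda_n|^2$ suffers from the logarithmic divergence which rules out Riesz bases in \cite{BBB}. However, the vector $\int g(z)(N-z)^{-1}u\,dm(z)$ makes sense for every bounded $g$ with compact support, as the value at $g$ of the transposed Hilbert transform. The weight is now the modulus of the perturbation determinant, and we need bounded point evaluations for this weight. Area integrals of resolvents also underlie Dyn'kin's functional calculus \cite{Dy}.

The proof of Theorem~\ref{t3} uses the building blocks of the example in \cite[Section~4]{BBB}: circles carrying more and more equidistributed points, and the corresponding circulant matrices.

\subsection{}\label{ss12} The point evaluations come from two deep results on analytic capacity $\gamma$. Let $m$ be area measure and let $D(a,r)=\{z:|z-a|<r\}$.

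\smallskip
(A) (Tolsa \cite{T1}; see \cite[Theorems 2.16, 4.14, and 6.1]{T2}.) {\it There is an absolute constant $C$ such that every compact set $X\subset\CC$ carries a finite positive measure $\eta$ with $\gamma(X)\le C\eta(X)$ and
$$
\eta\Bigl\{z:\Bigl|\int_{|w-z|>\varepsilon}\frac{d\nu(w)}{w-z}\Bigr|>t\Bigr\}\le \frac{C\|\nu\|}{t}
$$
for all finite complex measures $\nu$ on $\CC$ and all $\varepsilon,t>0$.}

\smallskip
(B) (Aleman, Richter, and Sundberg \cite[Lemma~B]{ARS}.) {\it There are absolute constants $\varepsilon_1,C>0$ such that if $X\subset\overline{D(a,r)}$ is compact and $\gamma(X)<\varepsilon_1r$, then every polynomial $p$ satisfies}
$$
|p(a)|\le \frac C{r^2}\int_{D(a,r)\setminus X}|p|\,dm .
$$

Statement (B) grew out of Thomson's theorem on bounded point evaluations \cite{Th}. Tolsa's theorem was used to produce such evaluations in \cite{ARS} and by Brennan \cite{Br}.

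Theorems~\ref{t1}, \ref{t2}, and \ref{t3} are proved in Sections~\ref{pt1}, \ref{pt2}, and \ref{pt3}.

\section{Proof of Theorem~\ref{t1}}
\label{pt1}

We attach to $T$ an operator function $\Phi$, defined almost everywhere, which for \eqref{e0} reduces to the perturbation determinant. If $\XX_T(\Delta)=\{0\}$, a duality argument shows that $\Phi^{-1}$ is bounded on $\Delta$ outside a set of small analytic capacity. An area integral over the remaining set then corrects approximate eigenvectors to nonzero elements of $\XX_T(\Delta)$.

We begin with a vector form of (A) and (B). Let $\mu$ be a finite positive measure with compact support, and let $Y$ be a separable Hilbert space. For $f\in L^1(\mu;Y)$ we set
$$
\mathcal Cf(z)=\int\frac{f(w)}{w-z}\,d\mu(w)
$$
at the points where the integral converges absolutely. By Fubini's theorem, this defines $\mathcal Cf$ $m$-almost everywhere, and $\mathcal Cf$ is locally integrable.

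\begin{lemma}\label{l1}
There are absolute constants $\kappa,C>0$ with the following property. If $\int\|f\|\,d\mu\le\kappa r$, then
$$
\|p(a)\|\le\frac C{r^2}\int_{D(a,r)\cap\{\|\mathcal Cf\|\le1\}}\|p\|\,dm
$$
for all $a\in\CC$ and all polynomials $p$ with coefficients in a Hilbert space.
\end{lemma}

\begin{proof} Let $X$ be a compact subset of the Borel set $W=D(a,r)\cap\{\|\mathcal Cf\|>1\}$, and let $\eta$ be given by (A). Denote by $f_j$ the coordinates of $f$ in an orthonormal basis, and let $h=\sum_{j\le n}\xi_jf_j$, $\xi_j\in\CC$. The truncated Cauchy integrals of $h\,d\mu$ converge to $\mathcal Ch$ everywhere on $X$. Hence $\eta\{|\mathcal Ch|>t\}\le C\|h\|_{L^1(\mu)}/t$, and integration in $t$ gives
$$
\int|\mathcal Ch|^{1/2}\,d\eta\le C\eta(X)^{1/2}\|h\|_{L^1(\mu)}^{1/2}.
$$
Let the $\xi_j$ be independent standard complex Gaussian variables. Taking expectations, we obtain
$$
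\int\Bigl(\sum_{j\le n}|\mathcal Cf_j|^2\Bigr)^{1/4}d\eta\le C\eta(X)^{1/2}\Bigl(\int\|f\|\,d\mu\Bigr)^{1/2}.
$$
As $n\to\infty$, the left side increases to a limit which is at least $\eta(X)$. Therefore $\gamma(X)\le C\kappa r<\varepsilon_1r$ if $\kappa$ is small enough. For scalar $p$ we apply (B) and let $m(W\setminus X)\to0$. For vector $p$ we apply the scalar estimate to $\langle p(\cdot),p(a)\rangle$.
\end{proof}

Choose a normal operator $N$ on a space $\widetilde H\supset H$ such that $S=N^*|H$. Let $E$ be the spectral measure of $N$, and let $Q:\widetilde H\to H$ be the orthogonal projection. Then
\begin{equation}
\label{e1}
S^*Q=QN.
\end{equation}
Write $K=UV^*$ with Hilbert--Schmidt operators $U,V:\ell^2\to H$, and define a finite measure on Borel sets by
$$
\mu(B)=\|E(B)U\|_{\Sch_2}^2+\|E(B)V\|_{\Sch_2}^2 .
$$
We have $\|V^*QE(B)U\|_{\Sch_2}\le\mu(B)$. By the Radon--Nikodym theorem in the Hilbert space $\Sch_2=\Sch_2(\ell^2)$,
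$$
V^*QE(B)U=\int_BM\,d\mu,\qquad \|M(w)\|_{\Sch_2}\le1 .
$$
We set
$$
\Phi(z)=I+\mathcal CM(z).
$$

For a simple function $\phi=\sum\mathbf 1_{B_i}b_i$ with disjoint $B_i$ and $b_i\in\ell^2$, put $\widetilde J\phi=\sum E(B_i)Ub_i$. The terms are orthogonal, so $\widetilde J$ extends to a contraction from $L^2(\mu;\ell^2)$ to $\widetilde H$. Since $E(B)\widetilde J\phi=\widetilde J(\mathbf 1_B\phi)$, we have $N\widetilde J\phi=\widetilde J(w\phi)$. Thus the contraction $J=Q\widetilde J$ satisfies
\begin{equation}
\label{e2}
S^*J\phi=J(w\phi),\qquad V^*J\phi=\int M\phi\,d\mu,\qquad Jb=Ub
\end{equation}
for $\phi\in L^2(\mu;\ell^2)$ and for constant functions $b\in\ell^2$.

Fix $a\in\sigma(T)$ and $\Delta=\overline{D(a,2r)}$. We write $\|\cdot\|_1$ and $\|\cdot\|_\infty$ for the norms in $L^1(\Delta,m;\ell^2)$ and $L^\infty(\Delta,m;\ell^2)$. Given $g\in L^\infty(\Delta;\ell^2)$ and $\zeta\notin\Delta$, set
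\begin{gather*}
\widehat g(w)=\int_\Delta\frac{g(z)}{w-z}\,dm(z),\qquad Rg=J\widehat g,\\
g_\zeta(z)=\frac{g(z)}{z-\zeta},\qquad \|g\|_*=\|g\|_1+\|\widehat g\|_{L^2(\mu;\ell^2)} .
\end{gather*}
Since $\sup\|\widehat g\|\le Cr\|g\|_\infty$, the operator $R:L^\infty(\Delta;\ell^2)\to H$ is bounded. In particular, $Rg_\zeta$ is analytic in $\zeta\notin\Delta$. Also, $\|Rg\|\le\|g\|_*$.

\begin{lemma}\label{l2}
Let $g\in L^\infty(\Delta;\ell^2)$ and $d=\dist(\zeta,\Delta)>0$. Then
\begin{align*}
{\rm (a)}&\quad V^*Rg=\int_\Delta\Phi g\,dm-\int_\Delta g\,dm,\\
{\rm (b)}&\quad (T-\zeta)Rg_\zeta=Rg+U\int_\Delta\frac{\Phi(z)g(z)}{z-\zeta}\,dm(z),\\
{\rm (c)}&\quad \|Rg_\zeta\|\le C(d^{-1}+d^{-2})\|g\|_*,
\end{align*}
where $C$ depends only on $\mu(\CC)$.
\end{lemma}

\begin{proof} Part (a) follows from \eqref{e2} and Fubini's theorem. Writing $w-\zeta=(w-z)+(z-\zeta)$, we get
\begin{equation}
\label{e3}
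(w-\zeta)\widehat{g_\zeta}(w)=\widehat g(w)+\int_\Delta g_\zeta\,dm .
\end{equation}
By \eqref{e2}, this gives $(S^*-\zeta)Rg_\zeta=Rg+U\int_\Delta g_\zeta\,dm$. Adding $UV^*Rg_\zeta$ and using (a) for $g_\zeta$, we obtain (b). Finally,
$$
\|\widehat{g_\zeta}(w)\|\le 2d^{-1}\|\widehat g(w)\|+2d^{-2}\|g\|_1,\qquad w\in\CC.
$$
Indeed, for $|w-\zeta|\ge d/2$ this follows from \eqref{e3}. For the other $w$ we have $\dist(w,\Delta)\ge d/2$, and it follows from the definition. This proves (c).
\end{proof}

\begin{lemma}\label{l3}
Suppose that $\XX_T(\Delta)=\{0\}$. For every $\delta>0$ there is $C_\delta>0$ such that
$$
\Bigl\|\int_\Delta g\,dm\Bigr\|\le\delta\|g\|_*+C_\delta\|\Phi g\|_1,\qquad g\in L^\infty(\Delta;\ell^2).
$$
\end{lemma}

\begin{proof} Otherwise there are $g_n$ with $\|g_n\|_*=1$ and
$$
1\ge\Bigl\|\int_\Delta g_n\,dm\Bigr\|>\delta+n\|\Phi g_n\|_1 .
$$
Then $\|\Phi g_n\|_1\to0$. By Lemma~\ref{l2}~(c) and Montel's theorem, along a subsequence we have $Rg_n\to x$ weakly and $R(g_n)_\zeta\to x(\zeta)$ weakly for every $\zeta\notin\Delta$, where $x(\cdot)$ is analytic. By Lemma~\ref{l2}~(b), $(T-\zeta)x(\zeta)=x$. Hence $x=0$. Since $V^*$ is compact, Lemma~\ref{l2}~(a) shows that
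$$
\int_\Delta g_n\,dm=\int_\Delta\Phi g_n\,dm-V^*Rg_n\to0
$$
in norm along this subsequence, a contradiction.
\end{proof}

In the next two lemmas we use the bilinear pairing $b\cdot c=\sum b_jc_j$ on $\ell^2$.

\begin{lemma}\label{l4}
Suppose that $\XX_T(\Delta)=\{0\}$. There are a measurable set $\Omega\subset\Delta$ and a constant $C$ such that
\begin{itemize}
\item[(a)] $\Phi(z)$ is invertible and $\|\Phi(z)^{-1}\|\le C$ for $z\in\Omega$,
\item[(b)] $\max_{|z-a|\le r}\|p(z)\|\le C\int_\Omega\|p\|\,dm$ for all $\ell^2$-valued polynomials $p$.
\end{itemize}
\end{lemma}

\begin{proof} Let $P$ be the projection of $\ell^2$ onto the first $n$ coordinates. By dominated convergence, we can fix $n$ such that
$$
\int\|(I-P)M\|_{\Sch_2}\,d\mu\le\kappa r/8 .
$$
Then we fix $\delta>0$ such that $\sqrt n\,\delta\le1/8$ and $8n\delta\mu(\CC)^{1/2}\le\kappa r/2$.

Let $1\le j\le n$. Consider the $j$-th coordinate of $\int_\Delta g\,dm$ as a linear functional of the triple
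$$
(g,\widehat g,\Phi g)\in L^1(\Delta;\ell^2)\oplus L^2(\mu;\ell^2)\oplus L^1(\Delta;\ell^2).
$$
By Lemma~\ref{l3} and the Hahn--Banach theorem, it equals
$$
\int_\Delta\alpha_j\cdot g\,dm+\int y_j\cdot\widehat g\,d\mu+\int_\Delta\beta_j\cdot\Phi g\,dm,
$$
where $\|\alpha_j\|_\infty\le\delta$, $\|y_j\|_{L^2(\mu;\ell^2)}\le\delta$, and $\|\beta_j\|_\infty\le C_\delta$. By Fubini's theorem, the middle term is $\int_\Delta\mathcal Cy_j\cdot g\,dm$. We take for $g$ the products of indicator functions and coordinate vectors. It follows that for almost every $z\in\Delta$,
\begin{equation}
\label{e4}
b_j=\bigl(\alpha_j(z)+\mathcal Cy_j(z)\bigr)\cdot b+\beta_j(z)\cdot\Phi(z)b,\qquad b\in\ell^2,\ 1\le j\le n.
\end{equation}

The function
$$
f=\bigl(4(I-P)M,\,8y_1,\dots,8y_n\bigr)
$$
takes values in the Hilbert space $\Sch_2\oplus\ell^2\oplus\dots\oplus\ell^2$, and $\int\|f\|\,d\mu\le\kappa r$. Let $\Omega$ be the set $\Delta\cap\{\|\mathcal Cf\|\le1\}$, from which we remove the null set where $\Phi$ is undefined, or \eqref{e4} fails, or the bounds on $\alpha_j,\beta_j$ fail. Lemma~\ref{l1}, applied to the discs $D(z,r)\subset\Delta$ with $|z-a|\le r$, gives (b).

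Let $z\in\Omega$. Then $\|(I-P)\mathcal CM(z)\|\le1/4$ and $\sum_j\|\mathcal Cy_j(z)\|^2\le1/64$. By \eqref{e4} and by the identity $b=\Phi(z)b-\mathcal CM(z)b$, respectively,
\begin{align*}
\|Pb\|&\le\tfrac14\|b\|+\sqrt n\,C_\delta\|\Phi(z)b\|,\\
\|(I-P)b\|&\le\tfrac14\|b\|+\|\Phi(z)b\| .
\end{align*}
Hence $\|b\|\le2(1+\sqrt n\,C_\delta)\|\Phi(z)b\|$. Since $\Phi(z)-I$ is compact, the Fredholm alternative gives (a).
\end{proof}

\begin{lemma}\label{l5}
Let $\Omega$ be as in Lemma~\ref{l4}. Let $h$ be an $\ell^2$-valued function which is analytic for $|\zeta-a|>r/2$ and vanishes at infinity. Then there is $k\in L^\infty(\Omega;\ell^2)$ such that
$$
h(\zeta)=\int_\Omega\frac{k(z)}{z-\zeta}\,dm(z),\quad\zeta\notin\Delta,\qquad\|k\|_\infty\le C\max_{|z-a|=r}\|h(z)\|,
$$
with $C$ independent of $h$.
\end{lemma}

\begin{proof} By Lemma~\ref{l4}~(b) and the Hahn--Banach theorem, there is $k$ with the required bound such that
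$$
-\frac1{2\pi i}\int_{|z-a|=r}h(z)\cdot p(z)\,dz=\int_\Omega k\cdot p\,dm
$$
for all $\ell^2$-valued polynomials $p$. By uniform approximation on $\Delta$, the same holds for $p(z)=b/(z-\zeta)$ with $b\in\ell^2$, $\zeta\notin\Delta$. For this $p$ the left side is $h(\zeta)\cdot b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}] Suppose that $\XX_T(\Delta)=\{0\}$. Then $T-a$ is injective, because $\ker(T-a)\subset\XX_T(\Delta)$.

We claim that there is an orthonormal sequence $\{x_n\}\subset H$ with $(S-\bar a)x_n\to0$. Otherwise $S-\bar a$ has closed range and finite-dimensional kernel. By subnormality, $\ker(S-\bar a)\subset\ker(S^*-a)$. Thus $S^*-a$, and with it $T-a$, is semi-Fredholm of nonnegative (possibly infinite) index. Being injective, $T-a$ is then invertible, whereas $a\in\sigma(T)$. This proves the claim.

Put $D=D(a,r/2)$ and $x_n'=QE(D)x_n$. Since $\|(N-a)x_n\|=\|(S-\bar a)x_n\|\to0$, we have $\|x_n'-x_n\|\to0$. The functions
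$$
x_n'(\zeta)=Q\int_D\frac{dE(w)x_n}{w-\zeta},\qquad|\zeta-a|>r/2,
$$
are analytic, are locally uniformly bounded, and vanish at infinity. They tend weakly to zero at each point. Hence the functions $h_n(\zeta)=V^*x'_n(\zeta)$ tend to zero in norm, uniformly on $|\zeta-a|=r$. By \eqref{e1},
\begin{equation}
\label{e5}
(T-\zeta)x_n'(\zeta)=x_n'+Uh_n(\zeta).
\end{equation}

Let $k_n$ correspond to $h_n$ by Lemma~\ref{l5}. Set $g_n=\Phi^{-1}k_n$ on $\Omega$ and $g_n=0$ on $\Delta\setminus\Omega$. By Lemma~\ref{l4}~(a), $\|g_n\|_\infty\to0$, and so $\|Rg_n\|\to0$. By Lemma~\ref{l2}~(b),
$$
(T-\zeta)R(g_n)_\zeta=Rg_n+Uh_n(\zeta),\qquad\zeta\notin\Delta.
$$
Subtracting this from \eqref{e5}, we see that $x_n'-Rg_n\in\XX_T(\Delta)$. The norms of these vectors tend to $1$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t2}}
\label{pt2}

In the normal case, Theorem~\ref{t1} applies to both the operator and its adjoint, and the resulting subspaces are orthogonal. In the subnormal case it applies to the adjoint only, and we add S.~Brown's factorization technique.

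A compact set $X$ is called thick if there is a nonempty bounded open set $G$ such that
\begin{equation}
\label{e6}
\sup_{X\cap G}|f|=\sup_G|f|,\qquad f\in H^\infty(G).
\end{equation}
By \cite[Theorem~3]{B2}, if $X$ is not thick, then the rational functions with poles off $X$ are dense in $C(X)$.

The next lemma is due to Eschmeier and Prunaru \cite{EP}. We include a proof of the Hilbert space case.

\begin{lemma}\label{l6}
Let $X$ be thick. Suppose that $\XX_T(\Delta)\ne\{0\}$ for all closed discs $\Delta$ of positive radius centered on $X$. Then $T$ has a nontrivial invariant subspace.
\end{lemma}

\begin{proof} We may assume that $T$ has no eigenvalues. Let $G$ satisfy \eqref{e6}, and let $\mathcal Q$ be the Banach space of weak-star continuous functionals on $H^\infty(G)$. It contains the evaluations $\delta_\lambda$, $\lambda\in G$, and the evaluations of derivatives. By \eqref{e6} and the Hahn--Banach theorem, its unit ball is the closed absolutely convex hull of $\{\delta_\lambda:\lambda\in X\cap G\}$.

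Let $\mathcal A$ be the linear space of compact operators $\Theta:H^\infty(G)\to H$ with two properties: $\Theta p=p(T)\Theta1$ for all polynomials $p$, and the functional $[\Theta,y]:f\mapsto\langle\Theta f,y\rangle$ belongs to $\mathcal Q$ for all $y\in H$.

Fix $\lambda\in X\cap G$ and $0<2\varepsilon<\dist(\lambda,\partial G)$. Take a nonzero $x\in\XX_T(\overline{D(\lambda,\varepsilon)})$. The Laurent expansion of $x(\cdot)$ shows that $(2\varepsilon)^{-n}\|(T-\lambda)^nx\|\to0$. Choose $n_0\ge0$ for which this quantity is largest, and let $x_\varepsilon$ be the normalization of $(T-\lambda)^{n_0}x$. Then $\|(T-\lambda)^nx_\varepsilon\|\le(2\varepsilon)^n$ for all $n\ge0$. By the Cauchy estimates, the operator
$$
\Theta_\varepsilon f=\sum_{n\ge0}\frac{f^{(n)}(\lambda)}{n!}(T-\lambda)^nx_\varepsilon
$$
belongs to $\mathcal A$, and $\|\Theta_\varepsilon f-f(\lambda)x_\varepsilon\|=O(\varepsilon)\|f\|_\infty$ as $\varepsilon\to0$. Since $T-\lambda$ is injective, $x_\varepsilon\to0$ weakly. Hence, for $\Theta\in\mathcal A$, $y\in H$, and $c\in\CC$,
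\begin{equation}
\label{e7}
[\Theta+c\Theta_\varepsilon,\,y+\bar cx_\varepsilon]\to[\Theta,y]+c^2\delta_\lambda,\qquad\varepsilon\to0,
\end{equation}
in the norm of $\mathcal Q$. Here $[\Theta,x_\varepsilon]\to0$ because $\Theta$ is compact.

Fix $\lambda_0\in G$, put $L=\delta_{\lambda_0}/2$, and suppose that $\|L-[\Theta,y]\|<4^{-k}$. Choose a finite sum $\sum c_i^2\delta_{\lambda_i}$, with $\lambda_i\in X\cap G$ and $\sum|c_i|^2<4^{-k}$, at distance less than $4^{-k-1}$ from $L-[\Theta,y]$. Apply \eqref{e7} to its terms one at a time, making each new vector $x_\varepsilon$ almost orthogonal to the previous ones. We get $\Theta'\in\mathcal A$ and $y'\in H$ with
$$
\|L-[\Theta',y']\|<4^{-k-1},\qquad\|\Theta'1-\Theta1\|<2^{-k},\qquad\|y'-y\|<2^{-k}.
$$
We iterate, starting from $k=0$, $\Theta=0$, $y=0$. In the limit we obtain $x,y\in H$ with $\langle p(T)x,y\rangle=p(\lambda_0)/2$ for all polynomials $p$. In particular, $x,y\ne0$. The closed span of the vectors $T^n(T-\lambda_0)x$, $n\ge0$, is invariant, nonzero, and orthogonal to $y$.
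\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}] (a) Let $T=N+K$. If $\sigma(T)=\{a\}$, then the essential spectrum of $N$ is $\{a\}$. So $T-a$ is a nonzero compact operator, and Lomonosov's theorem \cite{Lo} gives a nontrivial hyperinvariant subspace.

Otherwise, take disjoint closed discs $\Delta_1,\Delta_2$ centered on $\sigma(T)$, and put $\Delta_2^*=\{\bar z:z\in\Delta_2\}$. By Theorem~\ref{t1}, both $\XX_T(\Delta_1)$ and $\XX_{T^*}(\Delta_2^*)$ are nonzero. If $x$ is in the first and $y$ is in the second, then
$$
\langle x(\zeta),y\rangle=\langle x(\zeta),(T^*-\bar\zeta)y(\bar\zeta)\rangle=\langle x,y(\bar\zeta)\rangle,\qquad\zeta\notin\Delta_1\cup\Delta_2.
$$
The two sides define an entire function, equal to $-\langle x,y\rangle/\zeta+O(\zeta^{-2})$ at infinity. Hence $\langle x,y\rangle=0$. The closure of $\XX_T(\Delta_1)$ is therefore a nontrivial hyperinvariant subspace.

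(b) Let $X=\sigma(S+K)$. If $X$ is thick, then so is the spectrum of $T=S^*+K^*$. By Theorem~\ref{t1} and Lemma~\ref{l6}, $T$ has a nontrivial invariant subspace. Its orthogonal complement is invariant under $S+K$.

Suppose that $X$ is not thick. Write $S=S_0\oplus S_1$, where $S_0$ is normal and the subnormal operator $S_1$, acting on $H_1$, has no normal direct summand. In particular, $S_1$ has no eigenvalues. For $\lambda\notin X$ the operator $S-\lambda$ is Fredholm of index zero, and hence so is $S_1-\lambda$. Thus $\sigma(S_1)\subset X$. The minimal normal extension $N_1$ of $S_1$ satisfies $\sigma(N_1)\subset\sigma(S_1)$, so $H_1$ is invariant under $f(N_1)$ for every rational $f$ with poles off $X$. These functions approximate $\bar z$ uniformly on $X$. Therefore $H_1$ reduces $N_1$, which forces $H_1=\{0\}$. So $S$ is normal, and either $S+K$ is scalar or (a) applies.
\end{proof}

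\section{Proof of Theorem~\ref{t3}}
\label{pt3}

A circulant matrix whose eigenvalues are equidistributed on a circle of radius $t$ becomes a Jordan block after a rank one perturbation of norm $t$, whatever the number of eigenvalues. We place about $1/t$ such circles along a path, choose their numbers of points in turn, each very large, and finish by a category argument. Perturbations built from Jordan blocks are a familiar tool in operator approximation, see \cite{He}.

For an operator $B$ on a finite-dimensional space, let $\Pi_\lambda(B)$ be its Riesz projection at $\lambda$, which is zero if $\lambda\notin\sigma(B)$. Let $f_1,\dots,f_L$ be the standard basis of $\CC^L$, and let $Z_Lf_i=f_{i+1}$ for $i<L$, $Z_Lf_L=0$.

\begin{lemma}\label{l7}
Let $B$ act on a finite-dimensional Hilbert space $\mathcal E$, let $b$ be a cyclic vector for $B^*$, and let $\lambda\notin\sigma(B)$, $t>0$. Define an operator on $\mathcal E\oplus\CC^L$ by
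$$
B^{(L)}(x,y)=\bigl(Bx,\ \langle x,b\rangle f_1+(\lambda+tZ_L)y\bigr).
$$
Suppose that $(x_L,y_L)\in\ker\Pi_\lambda(B^{(L)})$ are unit vectors and that $x_L\to x$ along a sequence $L\to\infty$. Then $\Pi_\alpha(B)x=0$ for all $\alpha\in D(\lambda,t)$.
\end{lemma}

\begin{proof} Put $Yx=\sum_{i=1}^Lt^{i-1}\langle(B-\lambda)^{-i}x,b\rangle f_i$. Then $B^{(L)}(x,Yx)=(Bx,YBx)$. So the graph of $Y$ is an invariant complement to the root space $\{0\}\oplus\CC^L$, and it coincides with $\ker\Pi_\lambda(B^{(L)})$. Hence $y_L=Yx_L$, and in the limit
$$
t^{i-1}|\langle(B-\lambda)^{-i}x,b\rangle|\le1,\qquad i\ge1 .
$$
Thus the rational function $\langle(B-\zeta)^{-1}x,b\rangle$ has no poles in $D(\lambda,t)$. The same holds with $B^{*l}b$ in place of $b$, since $(B^l-\zeta^l)(B-\zeta)^{-1}$ is a polynomial in $\zeta$. By cyclicity, $(B-\zeta)^{-1}x$ has no poles in $D(\lambda,t)$.
\end{proof}

\begin{lemma}\label{l8}
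Let $B_0$ have simple eigenvalues on a finite-dimensional Hilbert space $\mathcal E_0$, and let $t,\varepsilon>0$. Let $\lambda_1,\dots,\lambda_n\notin\sigma(B_0)$ be distinct points such that $|\lambda_{k+1}-\lambda_k|<t$ and the discs $D(\lambda_k,t)$ cover $\sigma(B_0)$. Then there are integers $L_1,\dots,L_n$ and a block lower triangular operator $B_n$ on $\mathcal E_n=\mathcal E_0\oplus\CC^{L_1}\oplus\dots\oplus\CC^{L_n}$ such that
\begin{itemize}
\item[(a)] the diagonal blocks of $B_n$ are $B_0$ and $\lambda_k+tZ_{L_k}$, $1\le k\le n$, and its off-diagonal part has trace norm less than $\varepsilon$,
\item[(b)] $\|P_0x\|\le\varepsilon\|x\|$ for $x\in\ker\Pi_{\lambda_n}(B_n)$, where $P_0$ is the orthogonal projection onto $\mathcal E_0$.
\end{itemize}
\end{lemma}

\begin{proof} Let $d=\dim\mathcal E_0$ and $A_k=\sigma(B_0)\cap\bigcup_{i\le k}D(\lambda_i,t)$. We add the blocks one at a time, so that
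\begin{equation}
\label{e8}
\bigl\|\Pi_\alpha(B_0)P_0\,|\ker\Pi_{\lambda_k}(B_k)\bigr\|<\varepsilon/d,\qquad\alpha\in A_k .
\end{equation}
For $k=0$ this condition is void.

Suppose that $B_k$ is constructed. Its diagonal blocks have disjoint spectra, so it has one Jordan block for each eigenvalue. Hence $B_k^*$ has a cyclic vector $b$, and we may take $\|b\|<\varepsilon/n$. Form $B_k^{(L)}$ as in Lemma~\ref{l7}, with $\lambda=\lambda_{k+1}$. We claim that $B_{k+1}=B_k^{(L)}$ satisfies \eqref{e8} for large $L$.

If not, there are $\alpha\in A_{k+1}$ and a limit vector $x$ as in Lemma~\ref{l7} with $\|x\|\le1$ and $\|\Pi_\alpha(B_0)P_0x\|\ge\varepsilon/d$. Since $P_0B_k=B_0P_0$, we have $\Pi_\alpha(B_0)P_0x=P_0\Pi_\alpha(B_k)x$. So Lemma~\ref{l7} shows that $\alpha\notin D(\lambda_{k+1},t)$. Then $k\ge1$ and $\alpha\in A_k$. As $\lambda_k\in D(\lambda_{k+1},t)$, the same lemma gives $x\in\ker\Pi_{\lambda_k}(B_k)$. This contradicts \eqref{e8} for $B_k$ and proves the claim.

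Property (a) holds by construction. Summing \eqref{e8} for $k=n$ over $\alpha\in A_n=\sigma(B_0)$, we get (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}] The compact operators with finite norm
$$
\|K\|_\omega=\sup_n\frac{s_1(K)+\dots+s_n(K)}{\omega_n}
$$
form a Banach space, and $\|K\|\le\omega_1\|K\|_\omega\le C\|K\|_{\Sch_1}$. Let $\{e_j\}$ be the orthonormal eigenbasis of $N$, and let $H_d$ be the span of $e_1,\dots,e_d$. Let $\mathcal P_0$ consist of the operators $K$ such that, for some $d$, we have $KH\subset H_d$, $K|H_d^\perp=0$, and $\sigma((N+K)|H_d)\subset\DD$. The closure $\mathcal P$ of $\mathcal P_0$ in the norm $\|\cdot\|_\omega$ is a complete metric space containing $0$.

Let $D$ be an open disc with rational center and radius such that $\overline D\subset\DD$, and let $j,q\ge1$ be integers. Denote by $\mathcal F(D,j,q)$ the set of $K\in\mathcal P$ for which there are $x\in H$ and an analytic function $x(\cdot):D\to H$ with
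\begin{equation}
\label{e9}
|\langle x,e_j\rangle|\ge1,\qquad(N+K-\zeta)x(\zeta)=x,\quad\|x(\zeta)\|\le q,\quad\zeta\in D .
\end{equation}
Here $\|x\|\le q(\|K\|+2)$. By weak compactness and Montel's theorem, $\mathcal F(D,j,q)$ is closed. We show that it is nowhere dense.

It suffices to approximate each $K_0\in\mathcal P_0$ by elements of $\mathcal P_0\setminus\mathcal F(D,j,q)$. Take $d\ge j$ corresponding to $K_0$. After a small change of $K_0$, the operator $B_0=(N+K_0)|H_d$ has simple eigenvalues. Fix a polygonal path in $\DD$ which passes through these eigenvalues and ends at the center of $D$. For small $t>0$ we can choose points $\lambda_1,\dots,\lambda_n$ near this path which satisfy the hypotheses of Lemma~\ref{l8}, with
$$
\overline{D(\lambda_k,t)}\subset\DD,\qquad\lambda_n\in D,\qquad nt\le C_0,
$$
where $C_0$ does not depend on $t$. Apply that lemma with $\mathcal E_0=H_d$ and a small $\varepsilon$.

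The circulant matrix
$$
\lambda_k+tZ_{L_k}+t\langle\,\cdot\,,f_{L_k}\rangle f_1
$$
is normal, with eigenvalues $\lambda_k+te^{2\pi il/L_k}\in\DD$, $0\le l<L_k$. To each of these $L_1+\dots+L_n$ eigenvalues we assign its own basis vector $e_i$, $i>d$. By density, we can do this so that the distances to the corresponding eigenvalues of $N$ have sum less than $\varepsilon$. Identifying the orthonormal eigenvectors of the circulants with these basis vectors, we realize $\mathcal E_n$ as a coordinate subspace of $H$. Define $K$ by
$$
N+K=B_n\oplus(N|\mathcal E_n^\perp).
$$
Then $K\in\mathcal P_0$. Up to an operator of trace norm less than $2\varepsilon$, the difference $K-K_0$ is an orthogonal sum of $n$ rank one operators of norm $t$. Therefore
$$
\|K-K_0\|_\omega\le C\varepsilon+\sup_{l\ge1}\frac{\min(lt,C_0)}{\omega_l},
$$
which tends to zero as $t,\varepsilon\to0$, because $\omega_l\to\infty$. In particular, we may assume that $\|K-K_0\|\le1$.

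Suppose that \eqref{e9} holds, and let $x'$ be the orthogonal projection of $x$ onto $\mathcal E_n$. Then $(B_n-\zeta)^{-1}x'$ has no pole at $\lambda_n\in D$, that is, $x'\in\ker\Pi_{\lambda_n}(B_n)$. By Lemma~\ref{l8}~(b),
$$
1\le|\langle x,e_j\rangle|\le\|P_0x'\|\le\varepsilon q(\|K_0\|+3).
$$
This is false for small $\varepsilon$. Thus $\mathcal F(D,j,q)$ is nowhere dense.

If a closed set $F$ does not contain $\overline\DD$, then it misses one of the discs $\overline D$. A suitable multiple of any nonzero $x\in\XX_{N+K}(F)$ then satisfies \eqref{e9} for some $j$ and $q$. Hence, for $K$ in a residual subset of $\mathcal P$, all such manifolds $\XX_{N+K}(F)$ are zero. The map $K\mapsto K^*$ is an isometry of $\mathcal P$ onto the analogous space for $N^*$, so the same is true of the manifolds $\XX_{(N+K)^*}(F)$. By Baire's theorem, there is $K$ with both properties and with $\|K\|_\omega\le1$.

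Finally, $T=N+K$ has essential spectrum $\overline\DD$. For $|\lambda|>1$ the operator $T-\lambda$ is Fredholm of index zero, and $\ker(T-\lambda)\subset\XX_T(\{\lambda\})=\{0\}$. Hence $\sigma(T)=\overline\DD$.
\end{proof}

\end{document}
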